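\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{lem}[conj]{Lemma}
\newtheorem{cor}[conj]{Corollary}
\newtheorem{prop}[conj]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{rem}[conj]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\tc}{^{tC_2}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Embedding highly parallelizable manifolds]{The embedding conjecture for highly parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{embedding, deleted product, Tate construction, connective cover, bordism}

\begin{abstract}
The embedding conjecture predicts that every closed smooth $n$-manifold embeds in $\R^{2n-\alpha(n)+1}$, where $\alpha(n)$ is the binary digit sum of $n$. We prove it, in every dimension, for manifolds which are stably parallelizable over their $(\alpha(n){-}1)$-skeleton. No connectivity is assumed. We also prove it for all manifolds up to bordism over an arbitrary space. The general case of the conjecture is not settled here.
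\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the old problem of finding the smallest Euclidean space which contains a given manifold. Manifolds are smooth and closed, and (co)homology has coefficients in $\F$. We call $M$ \emph{$r$-parallelizable} if $TM$ is stably trivial over the $r$-skeleton, and we write $\alpha(n)$ for the number of ones in the binary expansion of $n$.

Cohen \cite{Cohen} proved that every $n$-manifold with $n\geq2$ immerses in $\R^{2n-\alpha(n)}$. It has long been expected that one more dimension suffices to remove the double points; see \cite{CohenSurvey} and \cite[\S6]{Melikhov}.

\begin{conj}[Embedding conjecture]\label{conj}
Every $n$-manifold embeds in $\R^{2n-\alpha(n)+1}$.
\end{conj}

\noindent
We do not prove Conjecture \ref{conj} in full. We obtain the exact conjectured bound, for all $n$, in two opposite situations. In Theorem \ref{thmA} the normal bundle is trivial in low dimensions, and in Theorem \ref{thmB} it is universal in low dimensions. Earlier work is reviewed in Section~\ref{ss:bg}.

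\begin{thmA}\label{thmA}
Let $M$ be a $c$-connected, $r$-parallelizable $n$-manifold, where $c,r\geq0$. Then $M$ embeds in $\R^{2n-d}$, where $d=\min\{c+r,\ \alpha(n)-1\}$.
\end{thmA}

\begin{cor}
Conjecture \ref{conj} holds for every $(\alpha(n){-}1)$-parallelizable $n$-manifold. In particular it holds for all almost parallelizable manifolds, for spin manifolds with $\alpha(n)\leq4$, and for string manifolds with $\alpha(n)\leq 8$, hence for all string manifolds of dimension less than $511$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thmA} with $c=0$ to each component. The space $B\mathit{Spin}$ is $3$-connected and $B\mathit{String}$ is $7$-connected.
\end{proof}

\begin{rem}
As $\alpha(n)\leq\log_2(n+1)$, the hypothesis involves only a skeleton of logarithmic dimension, and the fundamental group is arbitrary. The proof uses only that the stable normal spherical fibration is trivial over the $r$-skeleton. This assumption is used in an essential way in Lemma \ref{lem:untwist}, and we do not know how to remove it.
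\end{rem}

R.~L.~W.~Brown \cite{Brown} proved Conjecture \ref{conj} up to unoriented cobordism. Our second result reduces to his theorem when $X$ is a point.

\begin{thmA}\label{thmB}
Let $X$ be a space and let $n\geq1$.
\begin{enumerate}
\item Every unoriented bordism class in $\mathfrak N_n(X)$, and so every class in $H_n(X)$, is represented by a manifold which embeds in $\R^{2n-\alpha(n)+1}$.
\item Let $M$ be a connected $n$-manifold with stable normal bundle $\nu$. If there is a map $f\colon M\to X$ such that $(\nu,f)\colon M\to BO\times X$ is $\alpha(n)$-connected, then $M$ embeds in $\R^{2n-\alpha(n)+1}$.
\end{enumerate}
\end{thmA}

Both theorems are proved by lifting a fundamental class, after one suspension, to a highly connected cover. Binary digits enter through Theorem \ref{thmC}. To state it, let $\Gamma$ be the category of finite pointed sets, and call a functor on $\Gamma$ \emph{reduced} if its value on the one-point set is trivial. The \emph{linearization} of a reduced functor $F$ from $\Gamma$ to spectra is
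\[
PF=\colim_\ell\ \Sigma^{-\ell}\,|F(S^\ell_\bullet)|,
\]
where $S^\ell_\bullet$ is the simplicial $\ell$-sphere. Vector spaces are regarded as Eilenberg--MacLane spectra. A spectrum is \emph{$j$-connective} if its homotopy vanishes below degree $j$, and \emph{$j$-truncated} if its homotopy vanishes above degree $j$.

\begin{thmA}\label{thmC}
Let $w,m\geq1$, and let $m^+$ be the least integer such that $m^+\geq m$ and $\alpha(m^+)\leq w$. Let $Z$ be a reduced functor from $\Gamma$ to $w$-connected pointed spaces of finite type, and let $Z'$ be its $(w{+}1)$-connected cover. Then the cofibre of
\[
PH_m(\Omega Z')\longrightarrow PH_m(\Omega Z)
\]
is $(m^+-m)$-connective.
\end{thmA}

\subsection{Background}\label{ss:bg}
Whitney \cite{Whitney} embedded every $n$-manifold in $\R^{2n}$, and Haefliger \cite{Hae61} showed that $c$-connectedness saves $c$ dimensions in the metastable range. De Sapio \cite{DeSapio} obtained larger savings for stably parallelizable manifolds, again in terms of connectivity. Without connectivity, the classical results save a small fixed number of dimensions. Embeddings in $\R^{2n-1}$ were treated by Haefliger and Hirsch \cite{HH}, and embeddings in $\R^{2n-2}$ by Thomas \cite{Thomas} and others. Theorem \ref{thmA} overlaps with this work when $d\leq2$ or when $M$ is highly connected. Its point is that $d$ is unbounded when $c=0$.

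By a theorem of Haefliger \cite{Hae62}, Conjecture \ref{conj} is equivalent to the vanishing of a stable cohomotopy Euler class. The spectrum in which we place this class also appears in Klein's work on Poincar\'e embeddings \cite[Corollary C]{Klein}, where the Tate diagonal is likewise used. The image of the class in mod $2$ cohomology vanishes by Massey's theorem \cite{Massey}. The difficulty lies in the higher order obstructions, whose number grows with $\alpha(n)$.

Brown and Gitler \cite{BG} introduced their spectra to study the corresponding obstructions to immersions. The closest antecedent of Theorem \ref{thmC} is the work of Goerss, Lannes and Morel \cite{GLM} on representing mod $2$ homology classes of suspensions by maps from Brown--Gitler spaces. We need a lifting statement for homology theories with many Postnikov layers, and we obtain it by linearizing.

Three ingredients are borrowed. The vanishing of the linearization of a tensor product is the basic lemma of functor homology, due to Dold--Puppe and Pirashvili \cite{DP,Pirashvili}. The Eilenberg--Moore calculation in Section \ref{S:C} is that of Moore and Smith \cite{MS}. The doubling of stems in Lemma \ref{lem:coeff} is a form of Jones's lower bound for root invariants \cite{Jones}. The proof of Theorem \ref{thmA} does not use Cohen's theorem.

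\subsection*{Outline}
In Section \ref{S:obs} we express the embedding obstruction as the value of a natural map of spectra on the fundamental class. Theorem \ref{thmC} is proved in Section \ref{S:C}, Theorem \ref{thmA} in Section \ref{S:A}, and Theorem \ref{thmB} in Section \ref{S:B}.

\section{The embedding obstruction}\label{S:obs}

We work in the $\infty$-category of spectra, with sphere spectrum $\Sp$, and we put $H=H\F$. An \emph{equivariant} spectrum means a spectrum with an action of $C_2$, in the Borel sense. Let $\sigma$ be the sign representation, let $\rho=1+\sigma$, and let $a\colon S^0\to S^\sigma$ be the inclusion. There is a fibre sequence
\[
G_{hC_2}\longrightarrow G^{hC_2}\longrightarrow G\tc .
\]
The Tate construction $G\tc$ is lax monoidal and vanishes on induced spectra. In particular $a$ induces an equivalence $G\tc\simeq(S^\sigma\wedge G)\tc$.

Write $NY=Y\wedge Y$, with the action exchanging the factors. The Tate diagonal is a natural map $\delta\colon Y\to(NY)\tc$, which for $Y=\Sp$ is the unit \cite[\S III.1]{NS}. Being natural, it commutes with assembly maps. Hence for $Y=S^n$ it is the image of the inclusion of fixed points $S^n\to(S^{n\rho})^{hC_2}$.

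We often use that the space of (equivariant) maps from a $(j{+}1)$-connective spectrum to a $j$-truncated one is contractible. This is the sense in which lifts, extensions and null-homotopies are called unique below, and it makes them natural.

\subsection{Null forms}
A \emph{null form} $(Y,G)$ consists of a spectrum $Y$, an equivariant map $q\colon NY\to G$, and a null-homotopy $h$ of $q\tc\circ\delta\colon Y\to G\tc$. Morphisms are required to respect $q$ and $h$. A null form can be pushed forward along an equivariant map $G\to G'$.

Suppose that $G$ is $j$-truncated and that $2i>j$. Then $q$ has a unique null-homotopy on $N(\tau_{\geq i}Y)$. This gives a second null-homotopy of $\tau_{\geq i}Y\to G\tc$, and comparing it with $h$ defines a natural map
\[
\Theta\colon\tau_{\geq i}Y\longrightarrow\Omega G\tc .
\]
These maps are compatible as $i$ varies. For $\mu\in\pi_nY$ with $2n>j$ we obtain $\Theta(\mu)\in\pi_{n+1}G\tc$. We need three constructions of null forms.

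\smallskip
(a) Let $L$ be a local system of spectra on a space $X$. Put $Y=\colim_XL$, and let $C(X;L)$ be the cofibre of the assembly map $\colim_XNL\to NY$. It is the homology spectrum of the pair $(X\times X,\Delta)$ with coefficients $L_x\wedge L_y$. By naturality $\delta$ factors as
\[
Y\to\colim_X\,(NL)\tc\to(\colim_XNL)\tc\to(NY)\tc ,
\]
so $(Y,C(X;L))$ is a null form, natural in $(X,L)$.

\smallskip
(b) For a pointed space $Z$, let $C(Z)$ be the suspension spectrum of the cofibre of the diagonal $Z\to Z\wedge Z$. For a spectrum $B$, pointed assembly gives in the same way a null form $(B\wedge Z,\,NB\wedge C(Z))$. For $Z=X_+$ this is (a) with constant coefficients.

\smallskip
(c) The \emph{suspension} of $(Y,G)$ is $(\Sigma Y,S^\rho\wedge G)$. Its null-homotopy is obtained from $\Sigma h$ through the equivalence $\Sigma G\tc\simeq(S^\rho\wedge G)\tc$. When $G$ is truncated, this equivalence carries $\Theta(\mu)$ to $\pm\Theta(\Sigma\mu)$, because it respects both null-homotopies. The diagonal of $\Sigma Z$ is the composite of assembly maps $\Sigma Z\to S^\rho\wedge Z\to S^\rho\wedge Z\wedge Z$. This gives a morphism of null forms
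\begin{equation}\label{eq:susp}
\big(B\wedge\Sigma Z,\ NB\wedge C(\Sigma Z)\big)\longrightarrow\big(\Sigma (B\wedge Z),\ S^\rho\wedge NB\wedge C(Z)\big)
\end{equation}
whose target is the suspension of (b).

\subsection{Haefliger's criterion}
For an $n$-manifold $M$, let $\xi=\R^n-TM$ be the stable normal bundle, of virtual rank zero. Let $\mu\in\pi_nM^\xi$ be the Pontryagin--Thom class. Put $C_M=C(M;S^\xi)$, so that $(M^\xi,C_M)$ is a null form.

\begin{prop}\label{prop:obs}
Let $n\geq4$, let $1\leq\beta\leq\alpha(n)$, and put $k=n-\beta+1$ and $G=\tau_{<\beta}C_M$. Then $M$ embeds in $\R^{2n-\beta+1}$ if and only if $\Theta(\mu)$ maps to zero under
\[
\pi_{n+1}G\tc\xrightarrow{\ \partial\ }\pi_nG_{hC_2}\xrightarrow{\ a^k\ }\pi_n(S^{k\sigma}\wedge G)_{hC_2}.
\]
\end{prop}

\begin{proof}
Put $p=n+k$. Since $n\geq4$ we have $n\geq2\alpha(n)+1$, and so $2p\geq3(n+1)$. Let $W$ be the complement of an open invariant tubular neighbourhood of the diagonal in $M\times M$. In this range $M$ embeds in $\R^p$ if and only if there is an equivariant map $W\to S(p\sigma)$ \cite{Hae62}. Such a map is a nowhere zero section of a rank $p$ vector bundle over $W/C_2$. As $\dim W<2(p-1)$, it exists if and only if the stable cohomotopy Euler class vanishes \cite[\S2]{Crabb}. Writing $D$ for Spanier--Whitehead duality, this class is the equivariant map
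\[
\Sp\xrightarrow{\ 1\ }DW_+\xrightarrow{\ a^p\ }S^{p\sigma}\wedge DW_+ .
\]

Dualize the cofibre sequence $W_+\to(M\times M)_+\to M^{\sigma\otimes TM}$. By Atiyah duality, the dual of the collapse map is the diagonal $M^{-\rho\otimes TM}\to N(M^{-TM})$. Therefore $S^{n\rho}\wedge DW_+\simeq C_M$, and the unit corresponds to $q\circ N\mu$. The Euler class becomes $a^k\varepsilon$, where $\varepsilon\in\pi_nC_M^{hC_2}$ is the composite
\[
S^n\longrightarrow S^{n\rho}\xrightarrow{\ q\circ N\mu\ }C_M .
\]

The spectrum $C_M$ is built from finitely many free cells, so $C_M\tc=0$. Thus $\varepsilon$ has a unique lift $\bar\varepsilon\in\pi_n(C_M)_{hC_2}$, and $a^k\varepsilon=0$ if and only if $a^k\bar\varepsilon=0$. The image of $\varepsilon$ in the Tate construction is $q\tc\delta\mu$, and $\bar\varepsilon$ is the lift determined by $h$. The image of $\varepsilon$ in $G^{hC_2}$ is null, by the null-homotopy of $S^{n\rho}\to G$ which was used to define $\Theta$. So the image of $\bar\varepsilon$ in $\pi_nG_{hC_2}$ is the boundary of the difference of the two null-homotopies, namely $\pm\partial\Theta(\mu)$.

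Finally, the fibre of $(S^{k\sigma}\wedge C_M)_{hC_2}\to(S^{k\sigma}\wedge G)_{hC_2}$ is $(k{+}\beta)$-connective. As $k+\beta=n+1$, this map is an isomorphism on $\pi_n$.
\end{proof}

\section{Proof of Theorem C}\label{S:C}

The functor $P$ is exact. With the model $S^\ell_\bullet=\Delta^\ell/\partial\Delta^\ell$, the simplicial object $F(S^\ell_\bullet)$ is trivial below simplicial degree $\ell$, so $P$ preserves $j$-connectivity. There is a natural map $F(S^0)\to PF$, which is an equivalence when $F(V)=E\wedge V$ for a fixed spectrum $E$.

\begin{lem}\label{lem:lin}
Let $U$ and $U'$ be reduced functors from $\Gamma$ to $\F$-vector spaces.
\begin{enumerate}
\item $U(S^0)\to\pi_0PU$ is surjective.
\item $P(U\otimes U')=0$.
\item For $s\geq1$, the spectrum $P\Lambda^sU$ is $(s{-}1)$-connective, and it vanishes unless $s$ is a power of $2$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\pi_\ell U(S^\ell_\bullet)$ is a quotient of $U(S^\ell_\ell)=U(S^0)$, which gives (1). By the Eilenberg--Zilber theorem $(U\otimes U')(S^\ell_\bullet)$ is $2\ell$-connective, which gives (2).

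For a connective complex $E$, d\'ecalage identifies the derived exterior power $L\Lambda^s(\Sigma E)$ with the $s$-fold suspension of the derived $s$-th divided power of $E$ \cite[I.4.3.2.1]{Illusie}. Derived divided powers preserve connectivity. So $\Lambda^sU(S^\ell_\bullet)$ is $(\ell{-}1{+}s)$-connective for $\ell\geq1$. If $s$ is not a power of $2$, choose $0<i<s$ with $\binom si$ odd. Then $\Lambda^s$ is a natural retract of $\Lambda^i\otimes\Lambda^{s-i}$, and (2) applies.
\end{proof}

It follows that if $U=\bigoplus_{d\geq1}U_d$ is graded, then the part of $\Lambda U$ of degree $m\geq 1$ satisfies
\begin{equation}\label{eq:ext}
P\big((\Lambda U)_m\big)\simeq\bigvee_{sd=m,\ s=2^i}P\Lambda^sU_d .
\end{equation}
For a contravariant functor with finite-dimensional values, $P$ will mean $P$ of the linear dual.

\begin{proof}[Proof of Theorem \ref{thmC}]
Call a positive integer \emph{special} if its digit sum is at most $w$. Twice a special integer is special. Put $\pi=\pi_{w+1}Z$, and consider the natural fibration of connected loop spaces
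\[
\Omega Z'\longrightarrow\Omega Z\longrightarrow K(\pi,w).
\]
Write $R'$, $R$ and $S$ for their cohomology Hopf algebras, in this order. Let $I\subseteq R$ be the image of $S$, and let $E\subseteq S$ be the Hopf kernel, so that $I=S\otimes_E\F$. Put $\bar R=R\otimes_I\F$. All of these are functors on $\Gamma$, reduced in positive degrees. By \cite{MM}, $S$ is free over $E$ and $R$ is free over $I$.

\emph{The generators of $S$, $I$ and $E$.} By Serre's calculation \cite{Serre}, $S$ is generated by classes whose degrees are sums of $w$ powers of $2$. So $S$ and $I$ are generated in special degrees.

The algebra $E$ has no nilpotents. For $w\geq2$ this holds because $S$ is polynomial. For $w=1$, a non-zero element of $E$ of least degree with square zero would be primitive. The primitives of $S$ with square zero have degree one, while $E^1=0$ because $S^1\to R^1$ is an isomorphism.

By Borel's theorem \cite[\S7]{MM}, each of $S$, $I$ and $E$ is a tensor product of algebras $\F[x]$ and $\F[x]/x^{2^i}$. Hence $E$ is polynomial. Moreover the Poincar\'e series of $S$ and $I$ are products of factors $(1-t^d)^{\pm1}$ with $d$ special. Their quotient is the series of $E$, and the exponents in such a product are unique. So the generators of $E$ have special degrees, all at least $2$.

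We now factor the map $R\to R'$ through $\bar R$ and treat the two factors separately.

\emph{The map $R\to\bar R$.} Let $\mathrm{gr}\,I$ be the associated graded algebra for the powers of the augmentation ideal. It is commutative and primitively generated. So it is the restricted enveloping algebra of its space of primitives $\mathfrak a$, which is spanned by iterated squares of generators \cite[\S\S6--7]{MM}. In particular $\mathfrak a$ is concentrated in special degrees. The Poincar\'e--Birkhoff--Witt filtration of $\mathrm{gr}\,I$ is natural and has associated graded $\Lambda\mathfrak a$. By \eqref{eq:ext}, $P\big((\mathrm{gr}\,I)^m\big)=0$ unless $m$ is special.

The kernel of $R\to\bar R$ has a natural filtration, finite in each degree, with quotients $\mathrm{gr}^pI\otimes\bar R$ for $p\geq1$. By Lemma \ref{lem:lin}(2), the map $P(\bar R^m)\to P(R^m)$ is therefore an equivalence unless $m$ is special. If $m$ is special, then $m^+=m$ and the cofibre is $0$-connective. In both cases the cofibre is $(m^+-m)$-connective.

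\emph{The map $\bar R\to R'$.} We use the Eilenberg--Moore spectral sequence of the fibration. It converges also for $w=1$ \cite{Dwyer}, since the fundamental group of an $H$-space acts trivially on the homology of its universal cover. By the two freeness statements, its $E_2$-term is naturally
\[
\Tor^S(R,\F)\cong R\otimes_I\Tor^E(\F,\F)\cong\bar R\otimes\Lambda U .
\]
Here $U_d$ is the space of indecomposables of $E$ of degree $d+1$, placed in homological degree $1$ and total degree $d$. This algebra is generated in homological degrees $0$ and $1$, so the spectral sequence collapses.

Thus $\bar R\to R'$ is injective, and its cokernel has a natural filtration with quotients $\bar R\otimes\Lambda^sU$ for $s\geq1$. By Lemma \ref{lem:lin}(2) and \eqref{eq:ext}, the cofibre of $P(R'^{\,m})\to P(\bar R^m)$ is a finite extension of spectra $\Sigma P\Lambda^sU_d$, where $sd=m$, $s$ is a power of $2$, and $d+1$ is special. Such a spectrum is $s$-connective by Lemma \ref{lem:lin}(3). The integer $m+s=s(d+1)$ is special, so $s\geq m^+-m$.

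Both cofibres are $(m^+-m)$-connective, and hence so is the cofibre of the composite.
\end{proof}

\section{Proof of Theorem A}\label{S:A}

For $n\leq2$ the theorem is Whitney's, and every $3$-manifold embeds in $\R^5$ \cite{Wall}. So let $n\geq4$, and put
\[
\beta=d+1\leq\alpha(n),\qquad e_0=\beta-1-c\leq r .
\]
The pair $(M\times M,\Delta)$ is $c$-connected, so $C_M$ is $(c{+}1)$-connective. If $e_0\leq0$ then $\tau_{<\beta}C_M=0$, and Proposition \ref{prop:obs} applies. We therefore assume that $e_0\geq1$.

Write $B_l=\tau_{<l}\Sp$ and $B=B_{e_0}$. These are commutative ring spectra, so there is an equivariant multiplication $NB\to B$, where $C_2$ acts trivially on $B$.

For $0\leq e\leq e_0$, say that a pointed space $Z$ has \emph{deficiency $e$} if it is $(\beta{-}e)$-connected. For example, $\Sigma M$ has deficiency $e_0$. Put
\[
G(Z)=\tau_{\leq\beta+1}C(Z),\qquad T(Z)=G(Z)\tc .
\]
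If $Z$ has deficiency $e$, then $C(Z)$ is $(\beta{+}2{-}e)$-connective. So $T(Z)=0$ when $e=0$, and for $l\geq e$ the identity of $G(Z)$ extends uniquely to a map
\begin{equation}\label{eq:act}
B_l\wedge G(Z)\longrightarrow G(Z).
\end{equation}
Pushing construction (b) forward along the multiplication of $B$ and \eqref{eq:act}, we obtain a null form $(B\wedge Z,G(Z))$ whenever $Z$ has deficiency $e_0$.

\subsection{Removing the normal bundle}

\begin{lem}\label{lem:untwist}
If $\Theta\colon\pi_{n+1}(B\wedge\Sigma M)\to\pi_{n+2}T(\Sigma M)$ is zero, then $M$ embeds in $\R^{2n-d}$.
\end{lem}

\begin{proof}
The homotopy of $BGL_1(B)$ lies in degrees at most $e_0$, and $\xi$ is trivial over the $e_0$-skeleton. So the local system $B\wedge S^\xi$ is constant. This gives a map $S^\xi\to B$ which on each fibre is Postnikov truncation. We obtain a morphism of null forms
\[
(M^\xi,C_M)\longrightarrow(B\wedge M_+,\ B\wedge C(M_+)).
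\]
The maps $S^{\xi_x}\wedge S^{\xi_y}\to B$ have $e_0$-connective fibres, and $(M\times M,\Delta)$ is $c$-connected. Hence $C_M\to B\wedge C(M_+)$ has $\beta$-connective fibre, and it identifies $\tau_{<\beta}C_M$ with $G_0=\tau_{<\beta}(B\wedge C(M_+))$.

Let $\mu'\in\pi_n(B\wedge M_+)$ be the image of $\mu$. By Proposition \ref{prop:obs} and construction (c), it suffices to show that $\Theta(\Sigma\mu')=0$ for the null form $(\Sigma (B\wedge M_+),S^\rho\wedge G_0)$.

The collapse $\Sigma (M_+)\to\Sigma M$ has a section, as a map of spaces. Since $\pi_nB=0$, this section induces a surjection on $\pi_{n+1}(B\wedge-)$. Together with \eqref{eq:susp} it gives a morphism
\[
(B\wedge\Sigma M,\ B\wedge C(\Sigma M))\longrightarrow(\Sigma (B\wedge M_+),\ S^\rho\wedge G_0).
\]
As $S^\rho\wedge G_0$ is $(\beta{+}1)$-truncated and $\tau_{\leq\beta+1}(B\wedge C(\Sigma M))=G(\Sigma M)$, this morphism factors through $(B\wedge\Sigma M,G(\Sigma M))$. The lemma follows from the naturality of $\Theta$.
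\end{proof}

\subsection{Reducing the coefficients}
On a space of small deficiency, $\Theta$ depends only on a small quotient of $B$. For $1\leq e\leq e_0$ put
\[
A_e=B_{\lceil e/2\rceil}\wedge\Sp/2^e .
\]
Thus $A_1=H$ and $A_2=H\Z/4$. Truncation and the reduction $\Sp/2^e\to\Sp/2^{e-1}$ define maps $B\to A_{e_0}\to\dots\to A_1$.

\begin{lem}\label{lem:coeff}
For $1\leq e\leq e_0$ there are maps
\[
\Theta_e\colon\tau_{\geq\beta+2}(A_e\wedge Z)\longrightarrow\Omega T(Z),
\]
natural in spaces $Z$ of deficiency $e$, with the following properties.
\begin{enumerate}
\item The restriction of $\Theta_{e_0}$ along $B\to A_{e_0}$ is $\Theta$.
\item For $e\geq2$, on spaces of deficiency $e-1$, the map $\Theta_e$ is naturally homotopic to the restriction of $\Theta_{e-1}$ along $A_e\to A_{e-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first halve the range of stems. For $1\leq l\leq e_0$ put $J_l=\tau_{\geq l}B$. As $NJ_l$ is $2l$-connective, multiplication induces a unique map $NB/NJ_l\to\tau_{<2l}B$. The fibre of $NB/NJ_l\to NB_l$ is induced from $J_l\wedge B_l$, and on induced spectra $a$ has a natural null-homotopy. So $a\colon NB/NJ_l\to S^\sigma\wedge NB/NJ_l$ extends over $NB_l$, and we obtain equivariant maps
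\[
\phi_l\colon NB_l\longrightarrow S^\sigma\wedge\tau_{<2l}B .
\]
They are compatible as $l$ varies, and $\phi_{e_0}$ is multiplication followed by $a$.

Let $Z$ have deficiency $e$, and let $2l\geq e$. Pushing construction (b) forward along $\phi_l$ and \eqref{eq:act} gives a null form $(B_l\wedge Z,\,S^\sigma\wedge G(Z))$, whose target is $(\beta{+}2)$-truncated. Identifying $(S^\sigma\wedge G(Z))\tc$ with $T(Z)$, we get natural maps
\[
\Theta^l\colon\tau_{\geq\beta+1}(B_l\wedge Z)\longrightarrow\Omega T(Z).
\]
They are compatible as $l$ varies, and $\Theta^{e_0}=\Theta$.

Next we reduce modulo $2^e$. We claim that the units of the rings $B_e\tc$ extend to maps $u_e\colon\Sp/2^e\to B_e\tc$ which are compatible as $e$ varies. Start with $B_0=0$, and suppose that $u_{e-1}$ is given. The obstruction to lifting it to $B_e\tc$, relative to the bottom cell, is an element $o$ of $\pi_0$ of the fibre $(\Sigma^{e-1}H\pi_{e-1}\Sp)\tc$. This is a Tate cohomology group of $C_2$, so $2o=0$. The reduction $\Sp/2^e\to\Sp/2^{e-1}$ has degree $2$ on the top cell. Its composite with $u_{e-1}$ thus has obstruction $2o$, and lifts to the required map $u_e$.

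If $Z$ has deficiency $e$, then \eqref{eq:act} gives a unital pairing $B_e\tc\wedge T(Z)\to T(Z)$. If $Z$ has deficiency $e-1$, this pairing factors through $B_{e-1}\tc$. So the maps $u_e$ give natural retractions $T(Z)/2^e\to T(Z)$, compatible as $e$ varies.

Finally, put $l=\lceil e/2\rceil$ and $Y=B_l\wedge Z$. As $(\tau_{\leq\beta}Y)/2^e$ is $(\beta{+}1)$-truncated, the map $\tau_{\geq\beta+2}(Y/2^e)\to Y/2^e$ lifts uniquely to $(\tau_{\geq\beta+1}Y)/2^e$. Define $\Theta_e$ to be the composite
\[
\tau_{\geq\beta+2}(Y/2^e)\longrightarrow(\tau_{\geq\beta+1}Y)/2^e\xrightarrow{\ \Theta^l\ }\Omega T(Z)/2^e\longrightarrow\Omega T(Z).
\]
Properties (1) and (2) follow from the compatibilities just noted.
\end{proof}

\begin{lem}\label{lem:tower}
The sequence $A_{e_0}\to\dots\to A_1\to0$ can be refined to a finite tower
\[
\dots\to A^{(1)}\to A^{(0)}\to A^{(-1)}=0,\qquad A_e=A^{(L_e-1)},
\]
in which the fibre $Q_s$ of $A^{(s)}\to A^{(s-1)}$ is a finite wedge of spectra $\Sigma^iH$ with $i\geq0$, and such that for $1\leq e\leq e_0$:
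\begin{enumerate}
\item $L_e+\beta\leq n$;
\item if $s<L_e$ and $\Sigma^iH$ is a summand of $Q_s$, then $s+i\leq2^e-2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $D_j=\Sigma^jH\pi_j\Sp\wedge\Sp/2$. This is a finite wedge of copies of $\Sigma^jH$ and $\Sigma^{j+1}H$, and $D_0=H$. The fibre of $B_l/2^e\to B_l/2^{e-1}$ is $B_l/2$, which has layers $D_0,\dots,D_{l-1}$. The fibre of $B_{l+1}/2^e\to B_l/2^e$ has $e$ layers equal to $D_l$. Using these layers, we get $L_e\leq e\lceil e/2\rceil$, and $i\leq\lceil e/2\rceil$ in (2). We make one economy: the fibre of $B_2/8\to B_1/8$ is $\Sigma H\vee\Sigma^2H$, and we count it as a single layer.

The first four layers are then $H$, $H$, $H$ and $\Sigma H\vee\Sigma^2H$. So for $e=1,2,3$ the largest values of $s+i$ are $0,1,5$. For $e\geq4$ we have $s+i\leq(e+1)\lceil e/2\rceil-1\leq2^e-2$. This proves (2). Since $e\leq\beta-1$ and $\beta\leq\alpha(n)$, we also have
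\[
L_e+\beta\leq\beta(\beta+1)/2\leq2^\beta-1\leq n.\qedhere
\]
\end{proof}

\subsection{Lifting to connected covers}
For a pointed space $K$ we define $(n{-}s)$-connective spectra $F^{(s)}(K)$, with natural maps to $A^{(s)}\wedge K$, starting from $F^{(-1)}=0$. As $F^{(s-1)}(K)$ is $(n{-}s{+}1)$-connective, the composite
\[
F^{(s-1)}(K)\longrightarrow A^{(s-1)}\wedge K\longrightarrow\Sigma Q_s\wedge K
\]
lifts uniquely to $\Sigma\tau_{\geq n-s}(Q_s\wedge K)$. Let $F^{(s)}(K)$ be the fibre of this lift. Put $F_e=F^{(L_e-1)}$. Then:
\begin{itemize}
\item $F_e(K)$ has a natural finite filtration with layers $\tau_{\geq n-s}(Q_s\wedge K)$, for $0\leq s<L_e$.
\item $\pi_nF_e(K)\to\pi_n(A_e\wedge K)$ is surjective, because the cofibre of $F_e(K)\to A_e\wedge K$ is $(n{-}1)$-truncated.
\item $\Sigma F_e(K)$ is $(\beta{+}2)$-connective, by Lemma \ref{lem:tower}(1).
\end{itemize}

For $V\in\Gamma$ put $Z(V)=\Sigma M\wedge V$, a wedge of copies of $\Sigma M$. For $0\leq e\leq e_0$ let $Z_e(V)$ be its $(\beta{-}e)$-connected cover, and let $K_e=\Omega Z_e$. These are reduced functors, $Z_e(V)$ has finite type and deficiency $e$, and $Z_{e_0}=Z$.

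\begin{lem}\label{lem:lift}
For $1\leq e\leq e_0$, the map $\pi_nPF_e(K_{e-1})\to\pi_nPF_e(K_e)$ is surjective.
\end{lem}

\begin{proof}
We show that the cofibre of $PF_e(K_{e-1})\to PF_e(K_e)$ is $(n{+}1)$-connective. It is enough to do this with $F_e$ replaced by $\tau_{\geq n-s}(\Sigma^iH\wedge-)$, where $i\geq0$ and $s+i\leq2^e-2$. The Postnikov layers of this functor are $\Sigma^{m+i}H_m(-)$ for $m\geq n-s-i\geq1$. Since $P$ preserves connectivity, only finitely many layers matter, and we may treat them one at a time.

By Theorem \ref{thmC} with $w=\beta-e$, the cofibre for the $m$-th layer is $(m^++i)$-connective. If $0\leq t\leq2^e-2$, then $\alpha(t)\leq e-1$, and so
\[
\alpha(n-t)\geq\alpha(n)-\alpha(t)\geq\beta-e+1>w .
\]
As $m\geq n-(2^e-2)$, it follows that $m^+\geq n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The equivariant spectrum $C(Z(V))$ is the wedge of $C(\Sigma M)\wedge V$ and an induced spectrum. The same is then true after truncation. So the assembly map $T(\Sigma M)\wedge V\to T(Z(V))$ is an equivalence, and $T(\Sigma M)\simeq P(T\circ Z)$.

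The composite $\Sigma F_e(K_e)\to A_e\wedge\Sigma\Omega Z_e\to A_e\wedge Z_e$ lifts uniquely to $\tau_{\geq\beta+2}(A_e\wedge Z_e)$. Following this lift by $\Theta_e$ and by $T(Z_e)\to T(Z)$, and applying $P$, we obtain homomorphisms
\[
\psi_e\colon\pi_nPF_e(K_e)\longrightarrow\pi_{n+2}T(\Sigma M),\qquad1\leq e\leq e_0 .
\]

We show by induction that $\psi_e=0$. By Lemma \ref{lem:lift} it suffices to check this on classes coming from $\pi_nPF_e(K_{e-1})$. For $e=1$ it holds because $T(Z_0)=0$. For $e\geq2$, Lemma \ref{lem:coeff}(2) shows that on $\pi_nPF_e(K_{e-1})$ the map $\psi_e$ factors through $\psi_{e-1}$, by way of the projection $F_e\to F_{e-1}$.

Now let $x\in\pi_n(B\wedge M)$. Lift its image in $\pi_n(A_{e_0}\wedge M)$ to $\pi_nF_{e_0}(M)$, and let $y$ be the image of this lift under
\[
F_{e_0}(M)\longrightarrow F_{e_0}(\Omega\Sigma M)=F_{e_0}(K_{e_0}(S^0))\longrightarrow PF_{e_0}(K_{e_0}).
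\]
The composite $\Sigma M\to\Sigma\Omega\Sigma M\to\Sigma M$ is the identity, so Lemma \ref{lem:coeff}(1) gives
\[
\Theta(\Sigma x)=\psi_{e_0}(y)=0 .
\]
The theorem follows from Lemma \ref{lem:untwist}.
\end{proof}

\section{Proof of Theorem B}\label{S:B}

We begin with homology classes. Here Theorem \ref{thmC} produces an unstable map to a Thom space, and so an embedding, directly.

\begin{prop}\label{prop:hom}
For $m\geq1$, every class $x\in H_m(X)$ is represented by a manifold which embeds in $\R^{2m-\alpha(m)+1}$.
\end{prop}

\begin{proof}
We may assume that $X$ is a finite connected pointed complex. Put $Z(V)=\Sigma X\wedge V$, and let $Z'$ be its $\alpha(m)$-connected cover. For $1\leq w<\alpha(m)$ we have $m^+>m$. Applying Theorem \ref{thmC} to the successive covers, we see that $\pi_0PH_m(\Omega Z')\to\pi_0PH_m(\Omega Z)$ is surjective. The homology suspension
\[
H_m(\Omega Z(V))\longrightarrow H_{m+1}(\Sigma X\wedge V)
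\]
is naturally split surjective, and the linearization of its target is $H_{m+1}(\Sigma X)$. By Lemma \ref{lem:lin}(1), the class $\Sigma x$ therefore lifts to a class $z\in H_{m+1}(Y)$, where $Y=Z'(S^0)$.

Put $k=m-\alpha(m)+1$, and consider the homomorphisms
\[
\pi_{m+k}(Y\wedge MO_{k-1})\to\pi^S_{m+k}(Y\wedge MO_{k-1})\to\widetilde{MO}_{m+1}(Y)\to H_{m+1}(Y).
\]
The first is surjective by the Freudenthal theorem, as $Y\wedge MO_{k-1}$ is $m$-connected and $k\leq m$. The cofibre of $\Sigma^\infty MO_{k-1}\to\Sigma^{k-1}MO$ is $(2k{-}1)$-connective. Its smash product with $Y$ is thus $(m{+}k{+}1)$-connective, and the second map is surjective. The third is surjective by Thom's theorem \cite{Thom}.

Choose a preimage of $z$, and compose it with $Y\to\Sigma X$ and with a section of $\Sigma (X_+)\to\Sigma X$. This gives a map
\[
S^{m+k}\longrightarrow X_+\wedge\Sigma MO_{k-1}\longrightarrow X_+\wedge MO_k .
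\]
By transversality we obtain an $m$-dimensional submanifold of $\R^{m+k}$, with a map to $X$ which represents $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) As an $\mathfrak N_*$-module, $\mathfrak N_*(X)$ is generated by any family of singular manifolds representing a basis of $H_*(X)$ \cite[\S17]{CF}. Every class in $\mathfrak N_m$ contains a manifold which embeds in $\R^{2m-\alpha(m)+1}$ \cite{Brown}. In view of Proposition \ref{prop:hom}, it suffices to embed a product $M_1\times M_2$ of manifolds which satisfy Conjecture \ref{conj}. Let their dimensions be $1\leq s\leq t$, with $s+t=n$.

If $s=1$, then $M_1$ is a union of circles, and rotating $M_2$ embeds the product in $\R^{2t-\alpha(t)+2}$. If $s\geq2$, then $M_1$ immerses in $\R^{p}$ with $p=2s-\alpha(s)$ \cite{Cohen}, while $M_2$ embeds in $\R^{q}$ with $q=2t-\alpha(t)+1$. As $p+q>2s$, the immersion can be perturbed to an embedding in $\R^{p+q}$. Its normal bundle has a trivial summand of rank $q$, so a tubular neighbourhood contains $M_1\times M_2$. In both cases the ambient dimension is
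\[
2n-\alpha(s)-\alpha(t)+1\leq2n-\alpha(n)+1 .
\]

(2) As in Section \ref{S:A}, we may assume that $n\geq4$. Take $\beta=\alpha(n)$. Let $\xi$ also denote the universal stable bundle over $BO\times X$. The $n$-th homotopy group of its Thom spectrum is $\mathfrak N_n(X)$. Put $G=\tau_{<\beta}C(BO\times X;S^\xi)$. Construction (a) gives a homomorphism
\[
a^k\partial\Theta\colon\mathfrak N_n(X)\longrightarrow\pi_n(S^{k\sigma}\wedge G)_{hC_2}.
\]
By naturality, its value on a singular manifold is the image of the obstruction of Proposition \ref{prop:obs}. By (1) it is therefore zero. Since $(\nu,f)$ is $\beta$-connected, the map $\tau_{<\beta}C_M\to G$ is an equivalence. So the obstruction for $M$ itself vanishes, and $M$ embeds in $\R^{2n-\alpha(n)+1}$.
\end{proof}

\end{document}
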